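\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\framed}[1]{\begin{center}\fbox{\begin{minipage}{0.96\textwidth}#1\end{minipage}}\end{center}}

\begin{document}

\title[Small periodic wave maps can blow up]{Arbitrarily small periodic wave maps\\ can blow up in finite time}
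\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that small data global regularity fails for wave maps from the standard three dimensional torus into closed manifolds. There are smooth metrics on $\T^{12}\times S^2$, arbitrarily close to the product metric, and initial data converging to a constant map in $C^\infty$, such that each solution blows up in finite time. Three is the lowest dimension in which this can happen. With $S^3$ in place of $S^2$, the blow-up persists under perturbation of the data. In the proof, a chaotic geodesic switches a parametric amplifier on and off. This transfers energy from the zero mode to a high frequency wave, which then focuses.
\end{abstract}

\maketitle

\section{Introduction}
Our aim is to decide whether a periodic wave map must stay smooth when its initial data are small. Given a closed Riemannian manifold $(N,g)$, we consider maps $u$ with values in $N$ satisfying
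\begin{equation}\label{eq:wm}
D_t\partial_t u-\sum_{i=1}^n D_i\partial_i u=0\quad\text{in }(0,T)\times\T^n,\qquad \T=\R/2\pi\Z.
\end{equation}
For $N=S^2$, this reads $u_{tt}-\Delta u=(|\nabla u|^2-|u_t|^2)u$. The equation is semilinear, and it conserves the positive energy $\int |u_t|^2+|\nabla u|^2\,dx$. Nevertheless, large solutions may blow up \cite{Sh,RS,RR}. This is why the convergence theory of Karper and Weber \cite{KW} for computing \eqref{eq:wm}, which is our starting point, is formulated for weak solutions. On $\R^n$, smallness removes the difficulty. By the theorems of Tao \cite{Tao1} and Tataru \cite{Tat}, smooth data with small critical norm give global smooth solutions, for every closed target. Through energy conservation and finite speed of propagation, small data regularity carries over to $\T^n$ for $n\le 2$. For $n\ge3$ this argument is unavailable, since the energy is supercritical.

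On compact domains, the literature on the instability of small solutions is mostly concerned with the growth of Sobolev norms; see \cite{Bo,CKSTT,KM}. That such a transfer of energy may end in a singularity was proposed by Bizo\'n and Rostworowski \cite{BR} for anti-de Sitter space. Moschidis \cite{Mo} proved black hole formation for the Einstein--massless Vlasov system from data that are small in a scale invariant norm. For certain wave maps on backgrounds with a time periodic metric, parametric resonance is known to obstruct small data global existence \cite{YGL}, but there the background supplies the energy. To our knowledge, blow-up from arbitrarily small smooth data has not been obtained for \eqref{eq:wm}.

Our main result, Theorem \ref{thm:main}, is that it occurs. \emph{Every $C^\infty$ neighborhood of the product metric on $\T^{12}\times S^2$ contains a metric $g$ with the following property. For each $n\ge 3$, there are a constant map $u_\infty$ and maximal smooth solutions $u^j$ of \eqref{eq:wm}, with lifespans $T_j$, such that}
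\[
(u^j,\partial_tu^j)|_{t=0}\to(u_\infty,0)\ \text{ in } C^\infty(\T^n),\qquad T_j<\infty\ \text{ for all } j.
\]
The metric does not depend on $j$. For the product metric, \eqref{eq:wm} consists of the equation in \cite{KW} and twelve free waves. Thus, an arbitrarily weak geometric coupling between these suffices to make small solutions singular.

The proof rests on the system
\begin{equation}\label{eq:red}
\Box r=\frac{\delta}{2}\chi'(r)\,\partial^\mu w\cdot\partial_\mu\overline w,\qquad
\partial^\mu\big((1+\delta\chi(r))\partial_\mu w\big)=0,
\end{equation}
which describes wave maps for the metric $dr^2+(1+\delta\chi(r))|dw|^2$. Here $r$ is a slowly turning angle, $w\in\C^2$, and $\chi$ is supported in an arc. The key point is that a further component of the wave map, moving along a chaotic geodesic, can turn $\delta$ on and off \emph{without being affected itself}, provided it does so while $r$ is outside the arc. With $\delta$ off, the flow is exactly linear, and we may wait as long as we like for favorable phases. Then one turn of $r$ with $\delta$ on moves a little energy into $w$. Repeating this, we build a wave of frequency $k$ and energy $O(1/k)$ that reaches amplitude one at its focus. There it enters a region of the target which drives the sphere component into a known singular solution.

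Several ingredients have predecessors. Gaining energy by alternating between the periodic orbits of a horseshoe goes back to Mather's acceleration mechanism; see \cite{GT}. Exact decoupling by bump functions is used by Marco and Sauzin \cite{MS}, following Herman, and recurrence is used to build diffusing orbits in \cite{GLS}. Fitting a nonlinearity to a prescribed solution, as we do in Lemma \ref{lem:trigger}, is an idea of Tao \cite{Tao2}. We stress that our metric is constructed for the purpose. We do not settle the question for the round sphere alone, or for the Neumann problem also treated in \cite{KW}, and we obtain no upper bound for $T_j$.

The paper has four more sections. In Section 2, we define the metric and show that it contains a switch. In Section 3, we use the switch to amplify small waves. The main result is proved in Section 4. In Section 5, we apply it to some particular targets and show that the blow-up can be stable.

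\section{The switched metric}
From now on $n=3$. We write $z=(t,x)$, raise Greek indices with $\mathsf m=\operatorname{diag}(1,-1,-1,-1)$, and set $\Box=\partial^\mu\partial_\mu$. For a symmetric $2$-tensor $h$ on the target, not necessarily positive, let
\[
\E(h,u)_I=\partial^\mu\big(h_{IJ}(u)\partial_\mu u^J\big)-\tfrac12\,\partial_Ih_{JK}(u)\,\partial^\mu u^J\partial_\mu u^K .
\]
This Euler--Lagrange expression is a covector along $u$ and is \emph{linear in $h$}. Equation \eqref{eq:wm} says that $\E(g,u)=0$. We use the standard local theory \cite{SS}: smooth data have a maximal smooth solution, which depends continuously on the data, and smooth solutions are unique in backward light cones.

Let $(M,g_M)$ be a closed manifold and $N=\T^{12}\times M$. We denote points of $N$ by
\[
(c,\ell,r,X,Y,\zeta)\in\T^2\times\T\times\T\times\T^4\times\T^4\times M,
\]
and identify the cover $\R^4$ of $\T^4$ with $\C^2$. In $\T^2$, let
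\[
O_0=\{|c_1|<1\},\qquad O_1=\{|c_1-\pi|<1\},
\]
and fix $\alpha\in C^\infty(\T^2)$ with $\alpha=0$ on $O_0$ and $\alpha=1$ on $O_1$. We also fix nonnegative $\chi\in C_c^\infty((1,2))$ and $\tilde\chi\in C_c^\infty((4,5))$ such that $\tilde\chi=1$ on $[4.2,4.8]$ and
\begin{equation}\label{eq:chi}
\widehat\chi(\nu)=\int_\R\chi(r)e^{-i\nu r}\,dr\neq0\quad\text{for all }\nu\in\R.
\end{equation}
To achieve \eqref{eq:chi}, multiply a bump function by $e^{ar}$. Its entire Fourier transform has countably many zeros, so all but countably many real $a$ will do. We regard $\chi$ and $\tilde\chi$ also as functions on $\T$.

\framed{
\begin{definition}\label{def:metric}
Let $\gamma$ be a metric on $\T^2$, let $b\in C^\infty(\T)$, and let $H_\ell$, $\ell\in\T$, be a smooth family of symmetric $2$-tensors in the variables $(X,Y,\zeta)$. For small $b$ and $H_\ell$, the \emph{switched metric} on $N$ is
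\begin{equation}\label{eq:g}
\begin{split}
g={}&\gamma+d\ell^2+dr^2+\big(1+\alpha(c)b(\ell)\chi(r)\big)\big(|dX|^2+|dY|^2\big)\\
&+g_M+\alpha(c)\tilde\chi(r)H_\ell .
\end{split}
\end{equation}
\end{definition}}

We first choose $\gamma$ so that its geodesics can follow any timetable.

\begin{lemma}\label{lem:clock}
Arbitrarily close to the flat metric in $C^\infty$, there is a metric $\gamma$ on $\T^2$ for which some $L>0$ has the following property. Given finitely many compact intervals $J_i$ at mutual distance at least $L$, and numbers $a_i\in\{0,1\}$, there is a unit speed geodesic $c$ with $c(J_i)\subset O_{a_i}$ for all $i$.
\end{lemma}

\begin{proof}
Start from $dc_1^2+f(c_1)^2dc_2^2$ with $f=1+\eps\sin^2c_1$. The circles $c_1=0$ and $c_1=\pi$ are closed geodesics along which the curvature $\mathsf K$ is negative, so they are hyperbolic. The equations $f^2\dot c_2=1$, $\dot c_1=(1-f^{-2})^{1/2}$ give a heteroclinic geodesic in $\{0<c_1<\pi\}$ and a returning one in $\{\pi<c_1<2\pi\}$. Along each, the normal part $J=(f^2-1)^{1/2}$ of the Killing field $\partial_{c_2}$ is a positive solution of $J''+\mathsf KJ=0$, and $J'/J$ is bounded.

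We make both connections transversal by a local change, in the spirit of \cite{Do}. Near one point of each geodesic, multiply the metric by $\exp(2\beta\operatorname{dist}^2)$. Here $\operatorname{dist}$ is the distance to that geodesic and $\beta\geq0$ is a small bump function, positive at the point. The curve remains a geodesic, and the curvature along it becomes $\mathsf K-2\beta$. If the stable and unstable manifolds were tangent along it, there would be a nonzero normal Jacobi field $I$ decaying exponentially at both ends. Integration by parts would give
\[
0=\int (I')^2-(\mathsf K-2\beta)I^2=\int J^2\big((I/J)'\big)^2+2\beta I^2,
\]
which is impossible. Let $\gamma$ be the resulting metric.

For the return map to $\{c_2=0\}$, the two fixed points and the two transversal heteroclinic orbits form a compact hyperbolic set. We use two standard facts about such sets \cite[\S6.4 and \S18.1]{KH}. Sufficiently fine pseudo-orbits are shadowed by true orbits, with any prescribed accuracy. Moreover, two orbits near the set which stay close for $m$ steps before and after a given index are, at that index, exponentially close in $m$.

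Take a large integer $N_0$. To each pair $(e,e')\in\{0,1\}^2$, associate an orbit segment of length $N_0$ leading from near the fixed point in $O_e$ to near the one in $O_{e'}$, taking it constant if $e=e'$. Every $\mathbf e\in\{0,1\}^\Z$ then gives a pseudo-orbit, and hence a geodesic $c$. Let $t_m(\mathbf e)$ be the time of its $(mN_0)$-th return, with $t_0=0$. For some $L_0$ independent of $\mathbf e$ and $m\geq 0$, we have
\begin{enumerate}
\item[(a)] $1\le t_{m+1}-t_m\le L_0$;
\item[(b)] $c([t_m,t_{m+1}])\subset O_e$ if $e_m=e_{m+1}=e$;
\item[(c)] $|t_m(\mathbf e)-t_m(\mathbf e')|\le L_0$ if $e_i=e_i'$ for all $i<m$.
\end{enumerate}
Here (c) follows by summing the exponentially small differences of the return times.

After a translation, all $J_i$ lie in $(0,\infty)$. Put $e_m=0$ for $m<0$. Once $e_i$ has been chosen for $i<m$, let $t_m^*$ be the value of $t_m$ for this sequence continued by zeros, and put $e_m=a_i$, where $J_i$ is an interval nearest to $t_m^*$. For the resulting sequence, $|t_m-t_m^*|\le L_0$. If $J_i$ meets $[t_m,t_{m+1}]$, both $t_m^*$ and $t_{m+1}^*$ are therefore within $2L_0$ of $J_i$. With $L=5L_0$, this gives $e_m=e_{m+1}=a_i$, and (b) applies.
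\end{proof}

Next, we relate \eqref{eq:g} to \eqref{eq:red}. Fix $\sigma_0,\delta>0$, let $r$ be real valued, and write $\bar r(t)$ for its spatial mean. A \emph{turn} is a solution $(r,w)$ of \eqref{eq:red}, with parameter either $\delta$ or $0$, during which $\bar r$ increases from one multiple of $2\pi$ to the next and
\begin{equation}\label{eq:turn}
|r-\bar r|\le\tfrac1{10},\qquad \tfrac13\sigma_0\le\bar r_t\le3\sigma_0 .
\end{equation}
The turn is \emph{free} if the parameter is $0$, and \emph{active} otherwise. Near the ends of a turn, both systems reduce to the free wave equation. A \emph{chain} is a smooth pair $(r,w)$, starting at $t=0$, that consists of finitely many consecutive turns of which the last is free.

\begin{lemma}\label{lem:decouple}
Let $\gamma$ be as in Lemma \ref{lem:clock}, and suppose that $b=\delta$ and $H_\ell=H$ for $\ell$ near $\ell_0$. Given a chain $(r,w)$, a number $A>0$, and $\zeta_0\in M$, set $X=(1+A^2)^{-1/2}w$. Then there is a geodesic $c(t)$ of speed $2L\sigma_0$ such that
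\[
u=(c,\ell_0,r,X,AX,\zeta_0)
\]
satisfies $\E(g,u)=0$, except possibly at those points of the last turn where $(X,AX,\zeta_0)\in\supp H$. During the last turn, $c\in O_1$ whenever $\bar r\in[3.9,5.1]$ modulo $2\pi$.
\end{lemma}

\begin{proof}
In each turn, consider the two time intervals on which $\bar r\in[0.9,2.1]$ and $\bar r\in[3.9,5.1]$ modulo $2\pi$. By \eqref{eq:turn}, all these intervals are at least $1/(2\sigma_0)$ apart. Lemma \ref{lem:clock} gives a geodesic of speed $2L\sigma_0$ that lies in $O_1$ on the first interval of each active turn and on the second interval of the last turn, and in $O_0$ on all the other intervals.

Outside the intervals, $r$ avoids the supports of $\chi$ and $\tilde\chi$. Inside them, $\alpha$ is constant near $c(t)$. Hence, apart from the stated exception, the metric near $u(t,x)$ is the product
\[
\gamma+d\ell^2+\big[dr^2+(1+\delta'\chi(r))(|dX|^2+|dY|^2)\big]+g_M,
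\]
where $\delta'$ is the parameter of the current turn. For the factor in brackets and $Y=AX$, the wave map equation is exactly \eqref{eq:red}.
\end{proof}

\section{A small wave may be amplified}
Let $B\subset\R^3$ be the open ball with center $(1,0,0)$ and radius $1/4$. For $k\geq1$, we set
\[
\Lambda_k=\{\xi\in\Z^3\cap kB:\ |\xi|^2\text{ is square-free}\}.
\]
In this section, we show that a standing wave with these frequencies can be grown from almost nothing.

\begin{theorem}\label{thm:amp}
Let $\sigma_0>0$, let $s\ge3$ be an integer, and let
\begin{equation}\label{eq:standing}
w_*(t,x)=\sum_{\xi\in\Lambda_k}a_\xi e^{i\xi\cdot x}\cos(|\xi|t),\qquad a_\xi\in\C^2,
\end{equation}
satisfy $E_*:=\sum|\xi|^2|a_\xi|^2\le\sigma_0^2/2$. For every $\eps>0$ and all sufficiently small $\delta>0$, there are a chain $(r,w)$ and a time $t_*$ in its last turn such that
\begin{enumerate}
\item[(i)] at $t=0$, the pairs $(r,r_t-\sigma_0)$ and $(w,w_t)$ have $H^s\times H^{s-1}$ norm less than $\eps$;
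\item[(ii)] $\bar r(t_*)$ is within $\eps$ of $9/2$ modulo $2\pi$;
\item[(iii)] on the last turn, $w(t,x)-w_*(t-t_*,x)$ has space-time $C^{s-2}$ norm less than $\eps$.
\end{enumerate}
\end{theorem}

The proof is given at the end of the section, after we have studied the effect of a single turn.

\subsection{The return maps $P_0$ and $P_\delta$}
At the start of a turn, we subtract a multiple of $2\pi$ and write $(r,r_t)=(\rho,\sigma+\rho_t)$, where $\rho$ and $\rho_t$ have mean zero. A \emph{state} is a pair $y=(\sigma,v)$, where $v=(\rho,\rho_t,w,w_t)$ has regularity $H^s\times H^{s-1}$ and $w_t$ also has mean zero. The states form a real Hilbert space. We define the squared norm as the sum of $\sigma^2$, $|\widehat w(0)|^2$, and
\[
\sum_{\xi\ne0}|\xi|^{2s}|\widehat f(\xi)|^2+|\xi|^{2s-2}|\widehat{f_t}(\xi)|^2,\qquad f=\rho,w.
\]

Let $\G=\prod_d\T$, where $d$ runs through the positive square-free integers, with its Haar probability measure $d\theta$. The numbers $\sqrt d$ are linearly independent over $\mathbb Q$ \cite{Be}. Hence, the characters of $\G$ may be labeled by the finite sums $\nu=\sum n_d\sqrt d$ with $n_d\in\Z$:
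\[
e_\nu(\theta)=\exp\Big(i\sum n_d\theta_d\Big).
\]
For $\xi\in\Z^3\setminus\{0\}$, the number $|\xi|$ is an integer multiple of a single $\sqrt d$. The mode $\xi$ of the free wave with data $v$ has the form $f_+e^{i|\xi|t}+f_-e^{-i|\xi|t}$. We let $\theta\in\G$ act on states by multiplying $f_\pm$ by $e_{\pm|\xi|}(\theta)$, leaving $\sigma$ and $\widehat w(0)$ fixed. This is a continuous action by linear isometries, which we write multiplicatively. The free evolution of $v$ is the action of $U(t)=(t\sqrt d)_d\in\G$.

Let $v_*$ consist of $\rho=\rho_t=0$ and the data of $w_*$. We work in the bounded, open, $\G$-invariant set
\[
\D=\big\{\sigma_0/2<\sigma<2\sigma_0,\ \ \|(\rho,\rho_t)\|<c_0,\ \ \|(w,w_t)\|<\|v_*\|+1\big\},
\]
where $c_0$ is so small that $|\rho|<1/20$ on $\D$.

To study one turn, we may take $\chi$ compactly supported in $\R$. Since $H^{s-1}(\T^3)$ is an algebra, \eqref{eq:red} has the form $\Box(r,w)=\delta\mathcal N_\delta$. The nonlinearity $\mathcal N_\delta$ maps $H^s\times H^{s-1}$ to $H^{s-1}$, and it is bounded and Lipschitz on bounded sets, jointly with $\delta$. For small $\delta$, Duhamel's formula therefore gives a solution on $[0,6\pi/\sigma_0]$ for every $y\in\D$, and
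\begin{equation}\label{eq:exp}
(r,w)=(r^0,w^0)+\delta(r^1,w^1)+O(\delta^2)
\end{equation}
in $H^s\times H^{s-1}$, uniformly in $t$ and $y$. Here $(r^0,w^0)$ is the free solution, while $(r^1,w^1)$ has zero data and solves
\begin{equation}\label{eq:first}
\Box r^1=\tfrac12\chi'(r^0)\,\partial^\mu w^0\cdot\partial_\mu\overline{w^0},\qquad
\Box w^1=-\partial^\mu\big(\chi(r^0)\partial_\mu w^0\big).
\end{equation}
In particular, \eqref{eq:turn} holds, and $\bar r$ reaches $2\pi$ at a unique time $T(y)$. Since $\int(1+\delta\chi(r))w_t\,dx$ is conserved, the data at that time again form a state, which we call $P_\delta y$. For a free turn, $P_0y=U(2\pi/\sigma)y$.

Both maps are continuous. They are also open. Indeed, the backward solution from a state near $P_\delta y$ stays near the original solution, and so crosses $\bar r=0$ at a state near $y$. Smooth states give smooth turns, by persistence of regularity.

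For $t\geq 2\pi/\sigma$, the pair $(r^1,w^1)$ is a free wave. Continue this free wave back to $t=0$, discard the mean of $r^1$, and call the resulting state $F(y)$. The map $F$ is bounded and Lipschitz on $\D$, and \eqref{eq:exp} gives
\begin{equation}\label{eq:kick}
U(-T(y))P_\delta y=y+\delta F(y)+O(\delta^2).
\end{equation}
We write $F^\theta(y)=\theta^{-1}F(\theta y)$.

\subsection{The phases may be chosen freely}
Fix a neighborhood $\mathcal O\subset\D$ of $(\sigma_0,0)$, which is open and so small that (i) holds for all its elements. Let $\Rc$ be the set of states obtained from $\mathcal O$ by finitely many applications of $P_0$ and $P_\delta$, without leaving $\D$. Let $\overline\Rc$ be its closure in $\D$.

\begin{lemma}\label{lem:reach}
The set $\overline\Rc$ is $\G$-invariant. For $y\in\overline\Rc$ and $\theta\in\G$, there is a state
\[
y^+=y+\delta F^\theta(y)+O(\delta^2),
\]
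with a uniform remainder, that belongs to $\overline\Rc$ if it belongs to $\D$.
\end{lemma}

\begin{proof}
Since the return maps are open, $\Rc$ is open. The states in $\Rc$ with transcendental $\sigma$ are therefore dense in $\overline\Rc$. For such a state, the number $1$ and the numbers $\sqrt d/\sigma$ are rationally independent. By Kronecker's theorem, the elements $U(2\pi m/\sigma)$, $m\geq1$, are dense in $\G$. As $U(2\pi m/\sigma)y=P_0^my\in\Rc$, we find that $\G y\subset\overline\Rc$, and the invariance follows by taking limits. By continuity, we also have $P_\delta(\overline\Rc)\cap\D\subset\overline\Rc$. In view of \eqref{eq:kick}, we may take $y^+=\theta^{-1}U(-T(\theta y))P_\delta(\theta y)$.
\end{proof}

\subsection{A suitable average is pure amplification}
A single active turn changes the shape of $w$ and creates waves in $r$. Both effects can be averaged out, thanks to the choice of $\Lambda_k$.

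\begin{lemma}\label{lem:avg}
There is a $\kappa>0$ and, for each $\sigma\in[\sigma_0/2,2\sigma_0]$, a continuous probability density $D_\sigma$ on $\G$ such that
\[
\int_\G F^\theta(\sigma,\lambda v_*)D_\sigma(\theta)\,d\theta=\kappa\Big(-\frac{\lambda^2E_*}{\sigma},\ \lambda v_*\Big)
\]
whenever $0\le\lambda\le1$ and $(\sigma,\lambda v_*)\in\D$.
\end{lemma}

\begin{proof}
Let $q(t)=\frac{d}{dt}\chi(\sigma t)$. Then $\int q=0$ and $\widehat q(\nu)=i(\nu/\sigma)\widehat\chi(\nu/\sigma)$, which is nonzero for $\nu\neq0$ by \eqref{eq:chi}. With $\omega$ running through the distinct values of $|\xi|$ on $\Lambda_k$, we set
\[
D_\sigma(\theta)=1+4\kappa\sum_\omega\re\frac{e_{2\omega}(\theta)}{\widehat q(2\omega)}.
\]
For small $\kappa$, this is a probability density for all $\sigma$ in the given interval.

For the state $\theta(\sigma,\lambda v_*)$, we have $r^0=\sigma t$, and the mode $\xi$ of $w^0$ is $\lambda a_\xi\cos(\omega t+\vartheta)$. Here $\omega=|\xi|$ and $e^{i\vartheta}=e_\omega(\theta)$. By \eqref{eq:first}, $\Box w^1=-qw^0_t$. Hence, for $t$ beyond the support of $q$, the mode $\xi$ of $w^1$ is
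\[
\lambda a_\xi\int\sin(\omega(t-t'))\,q(t')\sin(\omega t'+\vartheta)\,dt'
=\frac{\lambda a_\xi}{2}\re\big(\widehat q(2\omega)e^{i(\omega t-\vartheta)}\big).
\]
Applying $\theta^{-1}$ replaces $e^{-i\vartheta}$ by $e^{-2i\vartheta}$. Since $\int e_{-2\omega}D_\sigma\,d\theta=2\kappa/\widehat q(2\omega)$, the average is $\kappa\lambda a_\xi\cos(\omega t)$, as claimed.

Now consider a mode $\eta\neq0$ of the $\rho$ component of $F^\theta$. By \eqref{eq:first}, it is a linear combination of characters $e_\nu(\theta)$ with
\[
\nu=\pm|\xi|\pm|\xi'|\pm|\eta|,\qquad \xi,\xi'\in\Lambda_k,\quad \eta=\xi-\xi'.
\]
Its average vanishes if no such $\nu$ equals $0$ or one of the numbers $\pm2\omega$. Suppose first that $|\xi|\ne|\xi'|$. These are then two different members of the basis $\{\sqrt d\}$. As $|\eta|$ is a multiple of a single member, $\nu$ has an odd coefficient, whereas $0$ and $\pm2\omega$ have none. Suppose next that $|\xi|=|\xi'|$. Equality would then give
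\[
|\eta|\in\{0,\pm2|\xi|\}+\{0,\pm2\omega\}.
\]
Since $|\eta|$ is a nonzero multiple of a single $\sqrt d$, this forces $|\eta|\ge2\min(|\xi|,\omega)\geq3k/2$. But $|\eta|\le k/2$, so this is impossible too.

Finally, both $P_\delta$ and $\G$ preserve the energy
\[
\sigma^2+\frac{1}{(2\pi)^3}\int_{\T^3}\rho_t^2+|\nabla\rho|^2+|w_t|^2+|\nabla w|^2\,dx.
\]
By \eqref{eq:kick}, every $F^\theta$ is tangent to its level sets, and hence so is the average. This determines the $\sigma$ component.
\end{proof}

\subsection{Proof of Theorem \ref{thm:amp}}
Consider the curve
\[
y(\tau)=(\sigma(\tau),e^{\kappa\tau}v_*),\qquad \sigma(\tau)=(\sigma_0^2-e^{2\kappa\tau}E_*)^{1/2},\qquad -S\le\tau\le0,
\]
where $S$ is so large that $y(-S)\in\mathcal O$. It is a compact subset of $\D$ and does not depend on $\delta$. By Lemma \ref{lem:avg}, $y'(\tau)$ is an average of the vectors $F^\theta(y(\tau))$.

We follow this curve by the extremal shift rule of control theory \cite{KS}. Put $\tau_i=-S+i\delta$ and $y_0=y(-S)$. Given $y_i\in\overline\Rc$, let $\Delta_i=y_i-y(\tau_i)$. By the averaging property, there is a $\theta$ with
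\[
\big\langle \Delta_i,\ F^\theta(y(\tau_i))-y'(\tau_i)\big\rangle\le0 .
\]
Let $y_{i+1}$ be the corresponding state $y_i^+$ of Lemma \ref{lem:reach}. The maps $F^\theta$ are uniformly bounded and uniformly Lipschitz, so
\[
\|\Delta_{i+1}\|^2\le(1+C\delta)\|\Delta_i\|^2+C\delta^2 .
\]
Thus $\|\Delta_i\|^2\le C'\delta$ for $i\le S/\delta$. For small $\delta$, this keeps every $y_i$ in $\D$, and hence in $\overline\Rc$. We conclude that $\overline\Rc$ contains a state within $O(\sqrt\delta)$ of $y(0)$.

Let $t'=9/(2\sigma(0))$. By invariance, $\Rc$ contains a state within $O(\sqrt\delta)$ of $U(-t')y(0)$. Since smooth states are dense and the return maps are continuous, we may assume that it is reached from a smooth element of $\mathcal O$. Append one free turn, and let $t_*$ be the time $t'$ after its start. Then (i) holds. For small $\delta$, so do (ii) and (iii), by the linearity of the last turn and Sobolev embedding.
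\qed

\section{Small solutions blow up}
We say that $M$ \emph{admits blow-up} if there is a smooth wave map $Z_*:[-1,0)\times\R^3\to M$ whose derivative is unbounded on the cone $\{|x|\le|t|\}$. No smallness is required of $Z_*$. As we recall in Section 5, both $S^2$ and $S^3$ have this property.

\begin{theorem}\label{thm:main}
Let $M$ be a closed manifold admitting blow-up, and let $\mathcal U$ be an open $C^\infty$ neighborhood of the product metric on $N=\T^{12}\times M$. There are a metric $g\in\mathcal U$, a point $u_\infty\in N$, and smooth initial data on $\T^3$ converging to $(u_\infty,0)$ in $C^\infty$, such that each of the corresponding wave maps into $(N,g)$ has finite lifespan.
\end{theorem}

\begin{remark}
Taking the data independent of $x_4,\dots,x_n$, we obtain the same conclusion on $\T^n$ for every $n\ge3$, with the same $g$.
\end{remark}

To prove the theorem, we need a wave of the form \eqref{eq:standing} that focuses. Let $\psi_1\in C_c^\infty(B)$ be nonnegative and radial about the center of $B$, with integral one. Put $\psi=(\psi_1,(\xi_2+i\xi_3)\psi_1)$, so that $\int|\psi|<2$. We define the $\C^2$ valued free waves
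\begin{align*}
W(t,x)&=\int\psi(\xi)e^{i\xi\cdot x}\cos(|\xi|t)\,d\xi,\\
X_k(t,x)&=\frac1{k^3}\sum_{\xi\in\Lambda_k}\psi(\xi/k)e^{i\xi\cdot x}\cos(|\xi|t),
\end{align*}
and denote their first components by $W^1$ and $X_k^1$. The energy of $X_k$ is $O(k^{-6}k^3k^2)=O(1/k)$. It is here that we need three dimensions.

\begin{lemma}\label{lem:focus}
There is a $\varrho\in(1/2,1)$ such that $X_k(\cdot/k)\to\varrho W$ in $C^\infty_{\rm loc}$ as $k\to\infty$. Moreover, for each $T$,
\[
|X_k^1(z)|\le|W^1(kz)|+1-\varrho+o(1)\quad\text{uniformly on }[-T,T]\times[-\pi,\pi]^3 .
\]
\end{lemma}

\begin{proof}
For a prime $p$, let $\varrho_p$ be the proportion of residues $\xi$ modulo $p^2$ for which $p^2$ divides $|\xi|^2$. Then $\varrho_2=1/8$. For odd $p$, the congruence $|\xi|^2\equiv0$ has $p^2-1$ nonzero solutions modulo $p$. Each lifts to $p^2$ solutions modulo $p^2$, while the zero solution lifts to $p^3$. Thus $\varrho_p\le p^{-2}+p^{-3}\le\frac43p^{-2}$, and
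\[
\varrho:=\prod_p(1-\varrho_p)\ge1-\frac18-\frac43\Big(\frac{\pi^2}{8}-1\Big)>\frac12 .
\]
For fixed $P$, the conditions imposed on $\Lambda_k$ by the primes $p\le P$ are periodic, with density $\prod_{p\le P}(1-\varrho_p)$. The primes $P<p\le\sqrt k$ remove $O(k^3/P)$ further points of $kB$. Only $O(k^{3/2})$ positive integers below $2k^2$ are divisible by $p^2$ for some $p>\sqrt k$. By the divisor bound for sums of two squares, each of them equals $|\xi|^2$ for at most $O(k^{5/4})$ vectors $\xi$. Letting first $k$ and then $P$ tend to infinity, we obtain
\begin{equation}\label{eq:sieve}
\frac1{k^3}\sum_{\xi\in\Lambda_k}f(\xi/k)\to\varrho\int f,\qquad f\in C_c(B).
\end{equation}
All derivatives of $X_k(\cdot/k)$ are bounded uniformly in $k$, so the first claim follows.

By \eqref{eq:sieve}, replacing $\Lambda_k$ by $\Z^3$ changes $X_k^1$ by at most $1-\varrho+o(1)$. By Poisson summation, the full sum equals
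\[
\sum_{m\in\Z^3}W^1(kt,k(x+2\pi m)).
\]
The wave $W$ tends to zero at space-time infinity by dispersion, and $|W(t,x)|\le C|x|^{-4}$ for $|x|\ge2|t|$ by integration by parts. The terms with $m\neq0$ therefore contribute $o(1)$, uniformly on the given set.
\end{proof}

Near its focus, the wave takes values that it has not taken earlier in the turn. We need this in a form that tolerates errors.

\begin{lemma}\label{lem:hit}
There is a cylinder $K=\{|t-t_0|\le\lambda,\ |x|\le2\lambda\}$, with $0<\lambda<1$, that is embedded by $W$ and has the following property. Let $k_j\to\infty$, and let $I_j$ be intervals whose endpoints tend to $\mp\infty$. Let $W_j:I_j\times\R^3\to\C^2$ be smooth and $2\pi k_j$-periodic in $x$. Suppose that $W_j\to\varrho W$ in $C^\infty_{\rm loc}$ and
\begin{equation}\label{eq:off}
|W_j^1|\le|W^1|+1-\varrho+o(1)\quad\text{uniformly on }I_j\times[-\pi k_j,\pi k_j]^3 .
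\end{equation}
Then, for large $j$, the map $W_j$ embeds $K$, and $W_j(t,x)\notin W_j(K)$ for $t<t_0-\lambda$.
\end{lemma}

\begin{proof}
We have $W(t,x)=\widetilde W(t^2,x)$ with $\widetilde W$ analytic. Let $m=\int\xi_2^2\psi_1>0$. By symmetry, the four partial derivatives of $\widetilde W$ at the origin are
\[
\Big(-\frac12\int|\xi|^2\psi_1,\ 0\Big),\qquad(i,0),\qquad(0,im),\qquad(0,-m).
\]
They are independent over $\R$. Hence, there is a ball $Q$ about the origin such that $W$ is an injective immersion on $Q\cap\{t<0\}$.

The function $\phi=\re W^1=\int\psi_1\cos(\xi\cdot x)\cos(|\xi|t)\,d\xi$ equals one at the origin and tends to zero at infinity. It is less than one elsewhere, since equality would force $\xi\cdot x$ and $|\xi|t$ to be constant on an open set of $\xi$. As $\varrho>1/2$, we may choose $K\subset Q\cap\{t<0\}$ so close to the origin that
\begin{equation}\label{eq:K}
\min_K\phi>\max\Big(\sup_{\R^4\setminus Q}\phi,\ \frac{1-\varrho}{\varrho}\Big).
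\end{equation}

For large $j$, $W_j$ is an immersion on $K$. If the conclusion fails, then along a subsequence there are $z_j\in K$ and $z_j'\ne z_j$ with $t_j'<0$, $x_j'\in[-\pi k_j,\pi k_j]^3$, and $W_j(z_j)=W_j(z_j')$. By \eqref{eq:off} and \eqref{eq:K}, the points $z_j'$ are bounded. Passing to limits, we get $W(z)=W(z')$ with $z\in K$ and $t'\le0$. Now \eqref{eq:K} gives $z'\in Q$, and the injectivity of $\widetilde W$ near the origin gives $z'=z$. This is a contradiction, since $C^1$ convergence makes $W_j$ injective on a fixed neighborhood of $z$.
\end{proof}

We next use these values as coordinates, in order to drive the component in $M$. Let
\[
K'=\{t_0-\lambda\le t<t_0,\ |x|\le\tfrac32\lambda\},\qquad \mathcal C=K'\cap\{|x|\le t_0-t\}.
\]

\begin{lemma}\label{lem:trigger}
There are a smooth map $Z:(-\infty,t_0)\times\R^3\to M$ and a smooth symmetric tensor $h=h_{\mu\nu}(z,\zeta)\,dz^\mu dz^\nu$ on $\R^4\times M$ with the following properties. The map $Z$ equals a constant $\zeta_0$ for $t\le t_0-3\lambda/4$, and equals $Z_*(t-t_0,x)$ for $t\ge t_0-\lambda/2$. The tensor $h$ has compact support in $\operatorname{int}K\times M$ and vanishes for $t\geq t_0-\lambda/2$. Finally,
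\begin{equation}\label{eq:graph}
\E\big(g_M+h,\ z\mapsto(z,Z(z))\big)=0\quad\text{on }K'.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta(t)$ increase smoothly from $0$ to $1$ on $[t_0-3\lambda/4,t_0-\lambda/2]$ and be constant on either side. We take
\[
Z(t,x)=Z_*\big(\beta(t)(t-t_0,x)+(1-\beta(t))(-\lambda/2,0)\big).
\]
Embed $M$ isometrically in a Euclidean space, and let $\tau$ be the part of $\Box Z$ tangent to $M$. Put
\[
f_\nu=\tau\cdot\partial_\nu Z,\qquad V(z,\zeta)=\tau(z)\cdot(\zeta-Z(z)).
\]
These functions vanish outside the above time interval, and we extend them by zero to $t\geq t_0$. Along the graph, $V=0$. Listing the $z^\nu$ component first and the $\zeta$ component second, we therefore have
\[
\E(g_M,\cdot)=(0,\tau),\qquad \E(2V\,dt^2,\cdot)=-(\partial_{z^\nu}V,\nabla_\zeta V)=(f_\nu,-\tau).
\]
To cancel $f$, define a symmetric tensor $\Theta(z)$ whose only nonzero entries are
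\[
\Theta_{1\nu}=\Theta_{\nu1}=\int_0^{x_1}f_\nu\,dx_1\quad(\nu\ne1),\qquad
\Theta_{11}=\int_0^{x_1}\Big(f_1+\sum_{\nu\ne1}\partial^\nu\Theta_{\nu1}\Big)dx_1 .
\]
Since $\partial^1=-\partial_1$, we get $\partial^\mu\Theta_{\mu\nu}=-f_\nu$. Let $\Sigma=\Theta-\frac12\Theta^\mu_\mu\,\mathsf m$. Then $\Sigma-\frac12\Sigma^\mu_\mu\,\mathsf m=\Theta$, and so
\[
\E(\Sigma,\cdot)=\big(\partial^\mu\Sigma_{\mu\nu}-\tfrac12\partial_\nu\Sigma^\mu_\mu,\ 0\big)=(-f_\nu,0).
\]
We obtain $h$ by multiplying $\Sigma+2V\,dt^2$ by a cutoff in $x$ that equals one near $\{|x|\le3\lambda/2\}$ and is supported in $\{|x|<2\lambda\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The tensor $h$ is not small. Our first task is to replace it by a small tensor having the same effect, and this is the role of $Y$. For an embedding $\Phi:K\to\{|X|<\pi\}\subset\T^4$, let $h^\Phi=h^\Phi_{ab}(X,\zeta)\,dX^adX^b$ be the push-forward of $h$, extended by zero. For $A\geq1$, and with symmetrized products, we set
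\begin{equation}\label{eq:H}
\begin{split}
H^\Phi&=h^\Phi_{ab}\Big(\frac2A\,dX^adY^b-\frac1{A^2}\,dY^adY^b\Big)\\
&=h^\Phi-h^\Phi_{ab}\Big(dX^a-\frac{dY^a}{A}\Big)\Big(dX^b-\frac{dY^b}{A}\Big).
\end{split}
\end{equation}
By the first line, $H^\infty:=H^{\varrho W}$ tends to zero in $C^\infty$ as $A\to\infty$. We fix $A$, and $\gamma$ as in Lemma \ref{lem:clock}, such that \eqref{eq:g} with $b=0$ and $H_\ell=H^\infty$ belongs to $\mathcal U$.

\smallskip
\emph{The chains.} For $j\geq1$, let $\sigma_0=\eps=1/j$ and $s=j+2$. Choose $k_j\geq j$ so large that $w_*=(1+A^2)^{1/2}X_{k_j}$ satisfies $E_*\le\sigma_0^2/2$, and that the error in Lemma \ref{lem:focus} is at most $1/j$ for $T=6\pi j$. Theorem \ref{thm:amp} provides a number $0<\delta_j\le1/j$, a chain $(r_j,w_j)$, and a time $t_{*,j}$. On the last turn, which by \eqref{eq:turn} lasts at most $6\pi j$, define
\[
W_j(t,x)=(1+A^2)^{-1/2}\,w_j(t_{*,j}+t/k_j,\ x/k_j).
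\]
By (ii), (iii), and Lemma \ref{lem:focus}, these maps satisfy the hypotheses of Lemma \ref{lem:hit}. For large $j$, we also have $|W_j|<\pi$, so distinct values remain distinct in $\T^4$. Hence $H^j:=H^{W_j}$ is defined for large $j$, and $H^j\to H^\infty$ in $C^\infty$. Note that the chains solve \eqref{eq:red}, and have been constructed without reference to $g$.

\smallskip
\emph{The metric.} Fix $\beta_i\in C^\infty(\T)$, $i\geq1$, with disjoint supports and with $\beta_i=1$ near a point $\ell_i$. Since $\delta_j\to0$ and $H^j\to H^\infty$, we may choose $j_i\to\infty$ so rapidly that
\[
b=\sum_i\delta_{j_i}\beta_i,\qquad H_\ell=H^\infty+\sum_i\beta_i(\ell)(H^{j_i}-H^\infty)
\]
converge in $C^\infty$ and the metric $g$ in \eqref{eq:g} belongs to $\mathcal U$. Near $\ell_i$, we have $b=\delta_{j_i}$ and $H_\ell=H^{j_i}$.

\smallskip
\emph{The data.} For $j=j_i$, let $u=(c,\ell_i,r,X,AX,\zeta_0)$ be the map that Lemma \ref{lem:decouple} associates with $(r_j,w_j)$. We take its data at $t=0$. The geodesic has speed $2L/j$, and (i) controls the remaining components in $H^{j+2}\times H^{j+1}$. Passing to a subsequence along which $c(0)$ and $\ell_i$ converge, we see that the data tend to some $(u_\infty,0)$ in $C^\infty$.

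\smallskip
\emph{The singularity.} Let $i$ be large. On the last turn, we use the rescaled variables of $W_j$, in which \eqref{eq:wm} is unchanged. By Lemma \ref{lem:hit}, the point $(X,AX,\zeta_0)$ stays outside $\supp H^j$ up to the time $t_0-\lambda$. By Lemma \ref{lem:decouple}, $u$ is therefore a smooth wave map from the initial time up to that time. On $K'$, consider instead
\begin{equation}\label{eq:tildeu}
\tilde u=(c,\ \ell_i,\ r,\ W_j,\ AW_j,\ Z).
\end{equation}
On $K$, we have $r\in(4.2,4.8)$ modulo $2\pi$, by (ii) and \eqref{eq:turn}, and also $c\in O_1$. Near the image of $\tilde u$, the metric is thus the product of $\gamma+d\ell^2+dr^2$ and
\[
\big(|dX|^2+|dY|^2\big)+\big(g_M+h^{W_j}\big)+\big(H^j-h^{W_j}\big).
\]
The components $(c,\ell_i,r)$ solve their equations, because the turn is free. Each of the three tensors displayed contributes zero to $\E(g,\tilde u)$. For the first, this holds because $W_j$ is a free wave. For the second, it is \eqref{eq:graph} in the coordinates $X=W_j(z)$. By \eqref{eq:H}, the third is quadratic in the forms $dX^a-dY^a/A$, which vanish along $\tilde u$.

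Consequently, $\tilde u$ is a wave map on $K'$, and it has the same data as $u$ at $t=t_0-\lambda$. A global smooth solution with our initial data would have to agree with $\tilde u$ on the backward light cone $\mathcal C$. This is impossible, since $dZ$ is unbounded there.
\qed

\section{Some particular targets}
We end with two applications. The first concerns spheres and other symmetric spaces, and the second concerns stability.

\subsection{Spheres and symmetric spaces}
The sphere $S^3$ admits blow-up through the self-similar solution of Shatah \cite{Sh}, which was found in closed form in \cite{TS}:
\begin{equation}\label{eq:TS}
Z_*(t,x)=\frac{(-2tx,\ t^2-|x|^2)}{t^2+|x|^2}.
\end{equation}
For $S^2$, Rodnianski and Sterbenz \cite{RS} construct smooth wave maps in two space dimensions that concentrate a harmonic map at the origin, on a scale $o(T-t)$, as $t\to T<\infty$. After a translation and a rescaling, such a map is a valid $Z_*$, independent of $x_3$. This proves the statement in the introduction. The flat factor may also lie inside a curved target.

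\begin{corollary}
Suppose that a closed manifold $(N',g')$ contains the product $N=\T^{12}\times M$ as a totally geodesic embedded submanifold, where $M$ admits blow-up. Then the conclusion of Theorem \ref{thm:main} holds for metrics on $N'$ arbitrarily close to $g'$ in $C^\infty$. In particular, this applies to $(S^2)^{13}$, and to the unitary group $U(14)$ with its standard bi-invariant metric.
\end{corollary}

\begin{proof}
Let $g_0$ be the product metric, let $g$ be given by Theorem \ref{thm:main}, and let $\Pi$ be the nearest point projection onto $N$. Add $\Pi^*(g-g_0)$ to $g'$, using a fixed cutoff that equals one near $N$. In Fermi coordinates, this changes neither the mixed components of the metric nor the normal derivatives of its tangential components near $N$. Hence $(N,g)$ is totally geodesic for the new metric, and its wave maps are wave maps into $N'$. For the examples, use twelve equators and one sphere, or the subgroup $U(1)^{12}\times SU(2)$.
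\end{proof}

\subsection{The blow-up may be stable}
Donninger and Moscatelli \cite[Theorem 1.1]{DM} prove the following, without symmetry assumptions. Let smooth $S^3$ valued data on $\{|x|\le2\}$ be sufficiently close, in $H^m\times H^{m-1}$ for a fixed large $m$, to the data of \eqref{eq:TS} at $t=-1$. Then they generate a wave map on a backward light cone based in that ball, which is singular at the tip. We use this result only here.

\begin{corollary}
For $M=S^3$, the data in Theorem \ref{thm:main} may be taken in the $C^\infty$ interior of the set of all smooth data with finite lifespan.
\end{corollary}

\begin{proof}
Carry out the construction with \eqref{eq:TS}, and fix one of the resulting data. In the rescaled variables, let $B'$ be the ball $\{t=t_0-\lambda/4,\ |x|\le\lambda/2\}$. Its past, down to $t=t_0-\lambda$, lies in $K'$. Suppose that a sufficiently small perturbation of the data has a global smooth solution. By continuous dependence, first on $\T^3$ and then in this past, its data on $B'$ are close to those of \eqref{eq:tildeu}.

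The backward light cone with base $B'$ lies in $K\cap\{t\geq t_0-\lambda/4\}$. On this cone, $W_j$ avoids the projection of $\supp H^j$ to the $X$ factor. The metric is therefore a product with $S^3$ over a neighborhood of the image of $(c,\ell_i,r,W_j,AW_j)$. For small perturbations, the $\T^{12}$ component stays in this neighborhood, and the $S^3$ component is a wave map into the round sphere. After rescaling by $\lambda/4$, the result of \cite{DM} shows that this component is singular, a contradiction.
\end{proof}

\end{document}
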